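\documentclass[12pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,esint,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[2]{\|#1\|_{\underline{L}^2(#2)}}
\newcommand{\step}[1]{\smallskip\emph{Step #1.}}

\begin{document}

\title[Gevrey regularity in nonlinear homogenization]{Gevrey regularity and loss of analyticity in nonlinear homogenization}
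\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Armstrong, Ferguson and Kuusi showed that a smooth, uniformly convex random Lagrangian with a finite range of dependence has a smooth effective Lagrangian. We prove that analyticity is not inherited, and we measure the loss. If $L$ is of Gevrey class $s\geq1$ in the gradient variable, then $\Lb$ is of class $s+\theta$ for every $\theta>(1-\alpha)/(\alpha d)$, where $\alpha$ is the optimal De Giorgi--Nash exponent. If $L$ is asymptotically quadratic, the same holds for every $\theta>(1-\alpha)/d$, and this threshold is optimal for every dimension, ellipticity ratio and~$s$. In particular, the homogenized functional of an analytic Lagrangian can have minimizers which are not analytic. We also obtain the Lipschitz endpoint for Lagrangians of finite smoothness.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

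\section{Introduction}

\subsection{Motivation: Hilbert's 19th problem after homogenization}

We study the equation
\begin{equation}\label{e.pde}
-\nabla\cdot D_pL(\nabla u,x)=0
\end{equation}
in dimension $d\geq 2$, where $L(p,x)$ is uniformly convex in $p$ and is a random field in $x$ with a finite range of dependence. By a theorem of Dal Maso and Modica~\cite{DM}, its solutions are close on large scales to those of a deterministic equation
\begin{equation}\label{e.hom}
-\nabla\cdot D\Lb(\nabla \overline u)=0.
\end{equation}
How much of the regularity of $L$ in $p$ survives in the effective Lagrangian $\Lb$?

Armstrong, Ferguson and Kuusi~\cite[Theorem 1.1]{AFK2} proved that if $L$ is $C^{\NN+2,1}$, then $\Lb\in C^{\NN+2,\beta}_{\mathrm{loc}}$ for every $\beta<1$. This is the first part of their $C^\infty$ version of Hilbert's 19th problem in homogenization. Hilbert's own question was about analyticity. If $L$ is analytic in $p$ and periodic in $x$, the implicit function theorem applied to the cell problem shows that $\Lb$ is analytic. We show that this fails for random $L$, and we identify the regularity which takes its place.

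\subsection{Background: smoothness of effective coefficients and rare regions}

The quantitative theory for~\eqref{e.pde} began with the large-scale Lipschitz estimate of Armstrong and Smart~\cite{AS}. It was extended to differences of solutions in~\cite{AFK1}, which also contains the regularity of $\Lb$ up to $C^{2,1}$. Optimal homogenization rates were then obtained by Fischer and Neukamm~\cite{FN} and, for operators with superlinear growth, by Clozeau and Gloria~\cite{CG}. As far as we know, \cite{AFK2} is the strongest previous result on the smoothness of $\Lb$ in this setting. It gives no rate of growth for $D^k\Lb$ as $k\to\infty$. Duerinckx and Gloria~\cite{DG1,DG2} proved analytic and Gevrey dependence of linear homogenized coefficients on the density of inclusions, which is a different question.

That rare regions of a disordered medium can destroy analyticity while preserving smoothness goes back to Griffiths~\cite{Gr}. Two further ideas from the physics of composites lie behind our example. The nonlinear effective response is tied to moments of the local field~\cite{SH}, and the largest local fields are produced by rare funnel-shaped defects~\cite{MG}. Rare regions with worst-case coefficients are also used in~\cite[Section 3.6]{AKM} to show that the tail bound on the minimal scale is optimal.

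\subsection{Summary of the argument}

Here is a heuristic for the exponent. Let $\alpha$ be the optimal De Giorgi--Nash exponent. A ball of radius $R$ on which the coefficients are as bad as ellipticity allows has probability about $\exp(-R^d)$, and it multiplies the gradient of a solution by $R^{1-\alpha}$. The $n$th moment of the gradient of a linearized corrector should therefore be about
\[
\sup_R R^{(1-\alpha)n}\exp(-R^d)\approx n!^{(1-\alpha)/d},
\]
and this moment enters the $n$th derivative of $\Lb$.

For the upper bound, the difficulty is that $D^n\Lb$ involves many compositions of a singular integral operator, which is unbounded on $L^\infty$. We do not estimate derivatives. In the spirit of Bernstein's theorem, we approximate the corrector by holomorphic functions of the slope, with error $e^{-cn}$. These are built on a rapidly increasing sequence of length scales. At each scale, quantitative homogenization makes the residual small for \emph{real} slopes, and the two-constants theorem carries this to complex slopes. No homogenization theory for the complex equation is needed.

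For the lower bound, the difficulty is that extremal coefficient fields are not known when $d\geq3$, and nearly extremal ones are merely measurable. We show that they can be smoothed and nested inside one another with a bounded loss at each junction.

\subsection{Assumptions and notation}

Fix $d\geq2$, $\Lambda>1$ and $\K\geq1$. We normalize $L(0,x)=0$ and always assume, as in~\cite{AFK2}:
\begin{enumerate}
\item[(L)] $I\leq D_p^2L\leq\Lambda I$, $\;|D_pL(0,x)|\leq\K$, and $[D_pL(p,\cdot)]_{C^{0,1}(\R^d)}\leq\K(1+|p|)$.
\item[(P)] The law $\P$ of $L$ is invariant under $\Z^d$-translations in $x$, and the restrictions of $L$ to sets of points $x$ at distance at least one are independent.
\end{enumerate}
Smoothness is measured by one of the following conditions, with $\NN\geq1$ and $s\geq1$:
\begin{enumerate}
\item[(C$_\NN$)] $[D^k_pL]_{C^{0,1}(\R^d\times\R^d)}\leq\K$ for $2\leq k\leq\NN+2$.
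\item[(G$_s$)] $[D^k_pL]_{C^{0,1}(\R^d\times\R^d)}\leq\K^kk!^s$ for every $k\geq2$.
\end{enumerate}
The first is the hypothesis of~\cite{AFK2}. The second is its Gevrey form, and (G$_1$) expresses uniform analyticity in $p$. We call $L$ \emph{asymptotically quadratic} if:
\begin{enumerate}
\item[(Q)] There are a deterministic bounded function $\mu$ decreasing to $0$ and a random matrix field $a_\infty$ such that $|D^2_pL(p,x)-a_\infty(x)|\leq\mu(|p|)$.
\end{enumerate}
A typical Lagrangian satisfying (G$_1$) and (Q) is $\frac12p\cdot a(x)p+b(x)\sqrt{1+|p|^2}$.

We write $\av{f}{U}=(\fint_U|f|^2)^{1/2}$, $\square=(-\frac12,\frac12)^d$ and $\langle f\rangle=\E\int_\square f$. The corrector $\phi_p$ has a stationary gradient of mean zero and is such that $U_p(x):=p\cdot x+\phi_p(x)$ solves~\eqref{e.pde} in $\R^d$. We use the standard formulas
\begin{equation}\label{e.cell}
\Lb(p)=\min_{Y}\langle L(p+Y,\cdot)\rangle=\langle L(\nabla U_p,\cdot)\rangle,
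\qquad D\Lb(p)=\langle D_pL(\nabla U_p,\cdot)\rangle,
\end{equation}
where $Y$ ranges over stationary square-integrable gradient fields of mean zero. We put $a_p:=D^2_pL(\nabla U_p,\cdot)$.

A matrix field $a$ is \emph{admissible} if it is measurable, symmetric and $I\leq a\leq\Lambda I$. A function $v$ is \emph{$a$-harmonic} if $\nabla\cdot a\nabla v=0$. For $\vt\in(0,1)$, let
\[
\Gamma(\vt):=\sup\big\{\av{\nabla v}{B_\vt}: a\text{ admissible},\ v\text{ $a$-harmonic in }B_1,\ \av{\nabla v}{B_1}\leq1\big\}.
\]
By scaling, $\Gamma(\vt\vt')\leq\Gamma(\vt)\Gamma(\vt')$. By Fekete's lemma the limit
\begin{equation}\label{e.gamma}
\gamma:=\lim_{\vt\to0}\frac{\log\Gamma(\vt)}{\log(1/\vt)}\quad\text{exists, and}\quad\Gamma(\vt)\geq\vt^{-\gamma}\ \text{ for all }\vt.
\end{equation}
By the inequalities of Morrey and Caccioppoli, $\alpha=\alpha(d,\Lambda):=1-\gamma$ is the supremum of the exponents for which the De Giorgi--Nash H\"older estimate holds. We have $0<\alpha<1$, the second inequality by the example of Meyers~\cite{Me}. If $d=2$, then $\alpha=\Lambda^{-1/2}$~\cite{PS}. If $d\geq3$, then $\log(1/\alpha)$ is of order $\sqrt\Lambda$ for large $\Lambda$, by~\cite{BG} and a recent example of Guerra~\cite{Gu}.

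\subsection{Statement of the main results}

Our first theorem controls all derivatives of $\Lb$ at once.

\begin{theorem}[Gevrey regularity of $\Lb$]\label{t.upper}
Assume \textup{(G$_s$)}. Suppose that either
\[
\theta>\frac{1-\alpha}{\alpha d},\qquad\text{or}\qquad\text{\textup{(Q)} holds and }\ \theta>\frac{1-\alpha}{d}.
\]
Then for every $\M\geq1$ there exists $C(\theta,\M,s,\mu,d,\Lambda,\K)<\infty$ such that
\[
\sup_{|p|\leq\M}|D^k\Lb(p)|\leq C^k\,k!^{\,s+\theta}\qquad\text{for every }k\geq1.
\]
\end{theorem}

The second theorem shows that the threshold $(1-\alpha)/d$ cannot be lowered.

\begin{theorem}[Optimality]\label{t.lower}
For every $d\geq2$, $\Lambda>1$ and $s\geq1$, there is a random Lagrangian satisfying \textup{(L), (P), (G$_s$)} and \textup{(Q)}, for some $\K$ and $\mu$, such that
\[
\lim_{n\to\infty,\ n\text{ even}}\ \frac{\log|\partial_1^n\Lb(0)|}{n\log n}=s+\frac{1-\alpha}{d}.
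\]
In particular, there is an analytic $L$ for which the Taylor series of $\Lb$ at the origin has radius of convergence zero.
\end{theorem}

For example, in the plane the critical Gevrey index for analytic, asymptotically quadratic Lagrangians is $\frac32-\frac1{2\sqrt\Lambda}$. In any dimension, $1+\frac1d$ is the smallest index which works for all such Lagrangians and all $\Lambda$.

By classical elliptic theory~\cite{Fr}, the solutions of~\eqref{e.hom} inherit the Gevrey regularity in Theorem~\ref{t.upper}. They also inherit the obstruction, so Hilbert's question has a negative answer for homogenized functionals.

\begin{corollary}\label{c.hilbert}
For the Lagrangian of Theorem~\ref{t.lower}, equation~\eqref{e.hom} has a smooth solution in $B_1$ which belongs to no Gevrey class of index less than $s+(1-\alpha)/d$.
\end{corollary}

For finite smoothness there is no loss at all. The following endpoint of~\cite[Theorem 1.1]{AFK2} is a short consequence of the corrector estimates of that paper.

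\begin{theorem}\label{t.endpoint}
Assume \textup{(C$_\NN$)}. Then $\|D^2\Lb\|_{C^{\NN,1}(B_\M)}\leq C(\M,\NN,d,\Lambda,\K)$ for every $\M\geq1$.
\end{theorem}

Two questions are left open. We do not decide the borderline case $\theta=(1-\alpha)/d$. And without (Q), we only know that the optimal loss lies between $(1-\alpha)/d$ and $(1-\alpha)/(\alpha d)$. The reason is that $a_p$ may oscillate far below the unit scale at places where $\nabla U_p$ is large.

Section~\ref{s.scales} collects estimates for the linearized equation. Theorems~\ref{t.upper} and~\ref{t.lower} are proved in Sections~\ref{s.upper} and~\ref{s.lower}, and the other two results in Section~\ref{s.rest}. Appendix~\ref{a.det} contains the deterministic estimates.

\section{Estimates for the linearized equation on all scales}\label{s.scales}

In this section and the next we assume (G$_s$). Randomness enters through the following result.

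\begin{proposition}[{\cite[Theorems 1.2 and 1.3]{AFK1}}]\label{p.AFK}
Let $\sigma\in(0,d)$ and $\M\geq1$. There exist $\delta\in(0,\frac12]$, $C<\infty$ and a random variable $\X\geq1$ with $\E\exp((\X/C)^\sigma)\leq2$ such that:
\begin{enumerate}
\item[(i)] If $R\geq2\X$ and $u,u'$ solve~\eqref{e.pde} in $B_R$ with $\av{\nabla u}{B_R},\av{\nabla u'}{B_R}\leq\M$, then
\[
\av{\nabla(u-u')}{B_r}\leq CR^{-1}\av{u-u'}{B_R}\qquad\text{for }r\in[\X,R/2].
\]
\item[(ii)] If $|p|\leq\M$ and $R\geq\X$, then $\av{\phi_p-(\phi_p)_{B_R}}{B_R}\leq CR^{1-\delta}$.
\end{enumerate}
\end{proposition}

We enlarge $\X$ so that (i) also applies with a larger value of $\M$. Then, for $|p|,|q|\leq\M$ and $\X\leq r\leq R$,
\begin{gather}
\av{\nabla U_p}{B_r}\leq C,\qquad\av{\nabla U_p-\nabla U_q}{B_r}\leq C|p-q|,\label{e.large1}\\
\av{\nabla v}{B_r}\leq C\av{\nabla v}{B_R}\quad\text{if $v$ is $a_p$-harmonic in }B_R.\label{e.large2}
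\end{gather}
The first bound follows from (ii) and Caccioppoli's inequality, and the second from (i) and (ii) on sending $R\to\infty$. For~\eqref{e.large2}, let $u_h$ solve~\eqref{e.pde} in $B_R$ with boundary values $U_p+hv$. Then $(u_h-U_p)/h\rightharpoonup v$ in $H^1(B_R)$ as $h\to0$, and we apply (i) and Poincar\'e's inequality.

Let $\X_z$ be the translate of $\X$ by $z\in\Z^d$. Set $\kappa:=\gamma$ if (Q) is assumed, and $\kappa:=\gamma/\alpha$ otherwise.

\begin{proposition}\label{p.scales}
Let $\ep>0$. There exist $C<\infty$ and, for each $m\geq4$, a deterministic nonincreasing function $\omega:(0,\infty)\to[1,Cm^{\kappa+\ep}]$, equal to $1$ on $[m,\infty)$, with the following property. Suppose that $\X_z\leq m$ and $|x-z|\leq\sqrt d$. Then, for $|p|,|q|\leq\M$, $0<\rho\leq\rho'$ and every $a_p$-harmonic function $v$ in $B_{\rho'}(x)$,
\begin{align}
\av{\nabla v}{B_\rho(x)}&\leq Cm^\ep\,\frac{\omega(\rho)}{\omega(\rho')}\,\av{\nabla v}{B_{\rho'}(x)},\label{e.all1}\\
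\av{\nabla U_p-\nabla U_q}{B_\rho(x)}&\leq Cm^\ep\,\omega(\rho)\,|p-q|,\label{e.all2}\\
\|\nabla U_p\|_{C^{0,\alpha/2}(B_1(x))}&\leq Cm.\label{e.all3}
\end{align}
\end{proposition}

\begin{proof}
Fix $\gamma_1>\gamma$ close to $\gamma$, with $\alpha_1:=1-\gamma_1\geq\alpha/2$. After increasing $C$, the bounds~\eqref{e.large1} and~\eqref{e.large2} hold for balls centered at $x$ of radius at least $m$. The function $U_p$ solves $-\nabla\cdot b\nabla U_p=\nabla\cdot D_pL(0,\cdot)$ for an admissible $b$. Hence~\eqref{e.morrey} gives $\av{\nabla U_p}{B_4(x)}\leq Cm^{\gamma_1}$, and~\eqref{e.C1a} gives
\[
1+\|\nabla U_p\|_{C^{0,\alpha_1}(B_2(x))}\leq H:=Cm^{\gamma_1}.
\]
This proves~\eqref{e.all3}. Let $\ell:=1$ under (Q) and $\ell:=H^{-1/\alpha_1}$ otherwise, and define
\[
\omega(\rho):=\max\Big\{1,\ \frac{m}{\max\{\rho,\ell\}}\Big\}^{\gamma_1}.
\]
Its supremum is $m^{\gamma_1}$ in the first case and $Cm^{\gamma_1/\alpha_1}$ in the second. The difference $U_p-U_q$ is harmonic for the field~\eqref{e.bdef} with $u_1=U_p$ and $u_2=U_q$, and this field is $a_p$ when $q=p$. We obtain~\eqref{e.all1} and~\eqref{e.all2} by using~\eqref{e.large1} and~\eqref{e.large2} above the radius $m$, the estimate~\eqref{e.morrey} between $m$ and $\ell$, and Lemma~\ref{l.small} below~$\ell$.
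\end{proof}

\section{Gevrey regularity of the effective Lagrangian}\label{s.upper}

\subsection{Reduction to holomorphic approximation}

We use the two-constants theorem in the following form.

\begin{lemma}\label{l.two}
Let $F$ be a polynomial in $\zeta\in\C$ with values in a complex normed space, and let $\tau\leq1$. If $\|F\|\leq1$ for $|\zeta|\leq t$ and $\|F\|\leq\tau$ on $[-t,t]$, then $\|F\|\leq\tau^{1/2}$ for $|\zeta|\leq t/3$.
\end{lemma}

\begin{proof}
The function $\log\|F\|$ is subharmonic. In either half-disc, the harmonic measure of the semicircle at $\zeta$ is $\frac2\pi|\arg\frac{t+\zeta}{t-\zeta}|\leq\frac4\pi\arctan\frac13<\frac12$.
\end{proof}

\begin{proposition}\label{p.approx}
Under the hypotheses of Theorem~\ref{t.upper}, put $\nu:=s-1+\theta$. There exist $n_0,C<\infty$ and $c>0$ such that, for every integer $n\geq n_0$, every $|p|\leq\M$ and every unit vector $e$, there is a polynomial $F_n:\C\to\C^d$ with
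\[
\sup_{|\zeta|\leq n^{-\nu}}|F_n(\zeta)|\leq C,\qquad
\sup_{t\in[-n^{-\nu},n^{-\nu}]}|F_n(t)-D\Lb(p+te)|\leq Ce^{-cn}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.upper}]
The function $f(t):=D\Lb(p+te)$ is smooth by~\cite[Theorem 1.1]{AFK2}. For fixed $k\geq1$, compare the $k$th difference quotients of $f$ and $F_n$ at $0$ with step $h=e^{-cn/(2k)}$. They differ by $O(e^{-cn/2})$, and by Cauchy's estimates the second is within $O(hn^{\nu(k+1)})$ of $F_n^{(k)}(0)$. Thus $F_n^{(k)}(0)\to f^{(k)}(0)$ as $n\to\infty$.

By Lemma~\ref{l.two}, $|F_{n+1}-F_n|\leq Ce^{-cn/2}$ on the disc of radius $\frac13(n+1)^{-\nu}$. Cauchy's estimates give
\[
|f^{(k)}(0)|\leq Ck!\,n_0^{\nu k}+Ck!\sum_{n\geq n_0}3^k(n+1)^{\nu k}e^{-cn/2}\leq C^{k+1}k!^{\,1+\nu}.
\]
Since $1+\nu=s+\theta$, the theorem follows by polarization, which costs an exponential factor in $k$.
\end{proof}

\subsection{Construction of the approximations}

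\begin{proof}[Proof of Proposition~\ref{p.approx}]
Choose $\sigma<d$ and $\ep\in(0,1)$ such that
\begin{equation}\label{e.params}
3\ep+\frac{\kappa+3\ep}{\sigma}<\theta.
\end{equation}
We apply Section~\ref{s.scales} with $\M+1$ in place of $\M$. Constants do not depend on $n$, $p$, $e$ or the scale $r$ introduced below, and $n$ is always large. Let $m:=C_0n^{1/\sigma}$, and let $G$ be the event that $\X_z\leq m$ for all $z\in\Z^d\cap B_{2e^n}$. If $C_0$ is large, a union bound gives $\P[G^c]\leq Ce^{-n}$. In Steps 1--4 we work on $G$, where Proposition~\ref{p.scales} holds at every $x\in B_{e^n}$. Put
\[
a:=a_p,\qquad W_t:=\nabla U_{p+te}-\nabla U_p,\qquad E:=m^\ep,\qquad A:=\sup\omega,\qquad\eta:=\frac{n^{1-s-\ep}}{AE}.
\]
Note that $\eta\geq n^{-C}$.

\step{1} Norms and a localized solution operator. Let $m\leq r\leq e^{n/2}$ and $\lambda\in[0,1]$. Let $\rho^*$ be the point of $[1/r,r]$ closest to $\rho$, and define
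\[
\omega_\lambda(\rho):=\omega(\rho)\Big(\frac r{\rho^*}\Big)^\lambda,\qquad
\|f\|_\lambda:=\sup_{x\in\R^d,\ \rho>0}\frac{\av{f}{B_\rho(x)}}{\omega_\lambda(\rho)}.
\]
The norm $\|f\|:=\|f\|_0$ does not depend on $r$, and
\begin{equation}\label{e.norms}
\|f\|_\lambda\leq\|f\|\leq r^{2\lambda}\|f\|_\lambda,\qquad\|f\|\leq\|f\|_{L^\infty}\leq A\|f\|.
\end{equation}
For a $\C^d$-valued field $f$ and $y\in r\Z^d$, let $B^y:=B_{4dr}(y)$ and let $v_y\in H^1_0(B^y)$ solve $-\nabla\cdot a\nabla v_y=\nabla\cdot f$. Let $Tf$ be equal to $\nabla v_y$ on the cube $y+r\square$. Finally let $Sf:=\varphi*Tf$, where $\varphi$ is a standard mollifier at scale $1/r$.

All fields below are defined on a ball $B_R$ with $\frac14e^n\leq R\leq\frac12e^n$, and are extended by zero when norms are computed. The value $Sf(x)$ depends only on $f$ in $B_{6dr}(x)$, and at each application of $S$ we decrease $R$ by $10dr$. We will apply $S$ at most $Cn$ times in succession. We may therefore start from $R=\frac12e^n$ and omit $R$ from the notation.

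We claim that
\begin{equation}\label{e.S}
\|Sf\|\leq CE(\log r)\|f\|,\qquad\|Sf\|_\lambda\leq CE\lambda^{-1}\|f\|_\lambda\quad(\lambda>0).
\end{equation}
It suffices to estimate $\nabla v_y$ on a ball $B_\rho(x)$ which meets $y+r\square$ and has $\rho\in[1/r,r]$. Indeed, smaller balls are handled by the mollifier, and larger ones by covering. Put $\rho_i:=2^i\rho$, and let $I$ be such that $\rho_I\in(r/2,r]$. Split $f=\sum_{i=0}^If_i$, where $f_i$ is supported in $B_{\rho_{i+1}}(x)$ for $i<I$ and vanishes in $B_{\rho_i}(x)$ for $i\geq1$, the supports being disjoint. By the energy estimate, the corresponding solutions $v^i$ satisfy
\[
\av{\nabla v^i}{B_{\rho_i}(x)}\leq C\omega_\lambda(\rho_i)\|f\|_\lambda.
\]
For $i\geq1$, $v^i$ is $a$-harmonic in $B_{\rho_i}(x)$. By~\eqref{e.all1}, for all $i$,
\[
\av{\nabla v^i}{B_\rho(x)}\leq CE\,2^{-i\lambda}\omega_\lambda(\rho)\|f\|_\lambda.
\]
Summing over $i\leq I\leq C\log r$ proves~\eqref{e.S}.

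\step{2} The nonlinear map. Define
\begin{align*}
N_\infty(\xi,x)&:=D_pL(\nabla U_p+\xi,x)-D_pL(\nabla U_p,x)-a\xi,&&\xi\in\R^d,\\
N(\xi,x)&:=\sum_{k=2}^n\frac1{k!}D_p^{k+1}L(\nabla U_p,x)\,\xi^{\otimes k},&&\xi\in\C^d.
\end{align*}
We have $|D_p^{k+1}L|\leq\K^kk!^s$, and $k!\leq n^{k-1}$ for $k\leq n$. Hence, for $|\xi|\leq n^{1-s-\ep}$,
\begin{equation}\label{e.N}
|D_\xi N(\xi,x)|\leq Cn^{s-1}|\xi|,\qquad\text{and}\quad|N_\infty(\xi,x)-N(\xi,x)|\leq2^{-n}\ \text{ if $\xi$ is real}.
\end{equation}
Consider the polynomial map
\[
\Phi(\zeta,W):=\zeta e+S\big[\zeta ae+N(W,\cdot)\big].
\]
If $\|W\|,\|W'\|\leq\eta$, then~\eqref{e.norms} and~\eqref{e.N} give $|N(W)-N(W')|\leq Cn^{-\ep}E^{-1}|W-W'|$ pointwise. By~\eqref{e.S}, for any fixed $\lambda>0$ and large $n$,
\begin{equation}\label{e.contr}
\begin{aligned}
\|\Phi(\zeta,W)-\Phi(\zeta,W')\|&\leq(\log r)\|W-W'\|,\\
\|\Phi(\zeta,W)-\Phi(\zeta,W')\|_\lambda&\leq\tfrac12\|W-W'\|_\lambda.
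\end{aligned}
\end{equation}
By~\eqref{e.all2}, we may fix $t_0:=c\,n^{-\ep}\eta/E$ so that
\begin{equation}\label{e.Wsmall}
\|W_t\|\leq n^{-\ep}\eta\qquad\text{for }t\in[-t_0,t_0].
\end{equation}

\step{3} We show that there are $\beta>0$ and $C_1<\infty$ such that
\begin{equation}\label{e.consist}
\|W_t-\Phi(t,W_t)\|\leq n^{C_1}r^{-\beta}\qquad\text{for }t\in[-t_0,t_0].
\end{equation}
The function $w:=\phi_{p+te}-\phi_p$ satisfies $W_t=te+\nabla w$ and
\[
-\nabla\cdot a\nabla w=\nabla\cdot f,\qquad f:=tae+N_\infty(W_t,\cdot).
\]
On $2B^y$, it is within $Cr^{1-\delta}$ of a constant in $\underline L^2$, by Proposition~\ref{p.AFK}(ii), and $|\nabla w|\leq Cm$, by~\eqref{e.all3}. Comparing $w$ with its averages over balls of radius $r^{1-\delta'}$, where $\delta':=2\delta/(d+2)$, we get $\operatorname{osc}_{B^y}w\leq Cmr^{1-\delta'}$.

The function $w-v_y$ is $a$-harmonic in $B^y$ and equals $w$ on the boundary. The maximum principle, Caccioppoli's inequality and~\eqref{e.all1} yield
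\[
|W_t-te-Tf|=|\nabla(w-v_y)|\leq CEAm\,r^{-\delta'}\qquad\text{in }y+r\square.
\]
Next, $|W_t-\varphi*W_t|\leq Cmr^{-\alpha/2}$ by~\eqref{e.all3}. Finally, replacing $N_\infty$ by $N$ changes $Sf$ by at most $CEn2^{-n}\leq CEn/r$ in norm, by~\eqref{e.S} and~\eqref{e.N}. This proves~\eqref{e.consist} with $\beta:=\min\{\delta',\alpha/2\}$.

\step{4} Iteration over scales. Set
\[
Q:=3^{1/\ep},\qquad\tau_j:=n^{-\ep Q^j},\qquad t_j:=3^{-j}t_0,\qquad r_j:=\tau_j^{-b},\qquad\lambda:=\frac1{16b}.
\]
Since $n\leq\tau_j^{-1/\ep}$ and $\eta\geq n^{-C}$, we can choose the constant $b\geq1$ so large that
\begin{equation}\label{e.b}
r_j\geq m\quad\text{and}\quad n^{C_1}r_j^{-\beta}\leq\eta\,\tau_j^{Q+1}\qquad\text{for all }j.
\end{equation}
Let $J$ be the first index with $r_J>e^{n/2}$. For $j\leq J$ we construct polynomials $P_j(\zeta)$, whose coefficients are bounded vector fields, such that
\begin{equation}\label{e.ind}
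\sup_{|\zeta|\leq t_j}\|P_j(\zeta)\|\leq\eta\sum_{i<j}\tau_i^{1/4},\qquad\sup_{t\in[-t_j,t_j]}\|P_j(t)-W_t\|\leq\eta\tau_j.
\end{equation}
Note that $\sum_i\tau_i^{1/4}\leq1$. By~\eqref{e.Wsmall} we may take $P_0=0$.

Suppose that $P_j$ is given and $j<J$. We use Steps 1--3 with $r=r_j$, so that $r^{2\lambda}=\tau_j^{-1/8}$. Consider the residual
\[
Z(\zeta):=\Phi(\zeta,P_j(\zeta))-P_j(\zeta).
\]
For $|\zeta|\leq t_j$ we have $\|\Phi(\zeta,0)\|\leq C\eta\log r$ by~\eqref{e.S}, and hence $\|Z(\zeta)\|\leq C\eta\log r$ by~\eqref{e.contr}. For real $t\in[-t_j,t_j]$, we compare $P_j(t)$ with $W_t$. Then \eqref{e.contr} and~\eqref{e.consist}--\eqref{e.ind} give $\|Z(t)\|\leq C\eta\tau_j\log r$. By Lemma~\ref{l.two},
\[
\|Z(\zeta)\|\leq C\eta\,\tau_j^{1/2}\log r\qquad\text{for }|\zeta|\leq t_{j+1}.
\]

Now let $P^{(0)}:=P_j$ and $P^{(i+1)}(\zeta):=\Phi(\zeta,P^{(i)}(\zeta))$, and let $|\zeta|\leq t_{j+1}$. As long as the previous iterates have norm at most $\eta$, the second line of~\eqref{e.contr} gives $\|P^{(i)}-P_j\|_\lambda\leq2\|Z\|$. By~\eqref{e.norms},
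\[
\|P^{(i)}-P_j\|\leq C\eta\,\tau_j^{3/8}\log r\leq\eta\,\tau_j^{1/4}.
\]
By induction on $i$, every iterate satisfies the first bound in~\eqref{e.ind} with $j+1$ in place of $j$. For real $t\in[-t_{j+1},t_{j+1}]$, by~\eqref{e.contr}, \eqref{e.consist} and~\eqref{e.b},
\[
\|P^{(i+1)}(t)-W_t\|_\lambda\leq\tfrac12\|P^{(i)}(t)-W_t\|_\lambda+\eta\,\tau_j^{Q+1}.
\]
Take $P_{j+1}:=P^{(i)}$ for the first $i$ with $2^{-i}\leq\tau_j^Q$. Then
\[
\|P_{j+1}(t)-W_t\|\leq3\,\tau_j^{-1/8}\eta\,\tau_j^{Q+1}\leq\eta\,\tau_{j+1},
\]
which completes the induction. We have applied $S$ at most $C\sum_{j<J}\log r_j\leq Cn$ times.

\step{5} Conclusion. By the choice of $J$, we have $\tau_J\leq e^{-n/(2b)}$ and $Q^{J-1}\leq n$. The latter gives $3^J\leq3n^\ep$. Therefore, by~\eqref{e.params},
\[
t_J\geq\frac{c\,n^{1-s-3\ep}}{AE^2}\geq c\,n^{1-s-3\ep-(\kappa+3\ep)/\sigma}\geq n^{-\nu}.
\]
The polynomial $P_J$ is obtained by a fixed finite sequence of linear solves and polynomial operations, so its coefficients are measurable. Define
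\[
F_n(\zeta):=\E\Big[\mathbf 1_G\int_\square\big(D_pL(\nabla U_p,x)+aP_J(\zeta)+N(P_J(\zeta),x)\big)\,dx\Big].
\]
It is bounded by $C$ for $|\zeta|\leq t_J$, by~\eqref{e.norms}, \eqref{e.N} and~\eqref{e.ind}. For real $\zeta=t$, the same bounds show that, on $G$, the integrand differs from $D_pL(\nabla U_{p+te},x)$ by at most $C(\tau_J+2^{-n})$. By Cauchy--Schwarz, the event $G^c$ contributes at most $C\P[G^c]^{1/2}$ to the formula~\eqref{e.cell} for $D\Lb(p+te)$. This proves the proposition.
\end{proof}

\section{Optimality of the Gevrey exponent}\label{s.lower}

Put $a_0:=\frac{1+\Lambda}2I$, and let $\dot H^1$ be the space of functions on $\R^d$ with square-integrable gradient, modulo constants. We use two elementary facts.

First, suppose that the admissible fields $a,a'$ agree outside a set $O$. Suppose that $\nabla\cdot a\nabla u=\nabla\cdot a'\nabla u'$, and that $u'-u$ lies in $\dot H^1$ (or in $H^1_0$ of the domain). The energy estimate, which is symmetric in the two pairs, gives
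\begin{equation}\label{e.modify}
\begin{gathered}
\|\nabla(u'-u)\|_{L^2}\leq\|(a'-a)\nabla u\|_{L^2},\\
\Lambda^{-1}\|\nabla u\|_{L^2(O)}\leq\|\nabla u'\|_{L^2(O)}\leq\Lambda\|\nabla u\|_{L^2(O)}.
\end{gathered}
\end{equation}
If $b=a_0$ outside a bounded set, $X^b_\xi$ denotes the $b$-harmonic function with $X_\xi^b-\xi\cdot x\in\dot H^1$.

Second, suppose that $g\in\dot H^1$ is harmonic outside a ball centered at $0$. By expansion in spherical harmonics, $\mathcal E(T):=\int_{|x|>T}|\nabla g|^2$ is a positive combination of powers $T^{-k}$ with $k\geq1$. Thus, outside that ball,
\begin{equation}\label{e.exterior}
T\mathcal E(T)\ \text{is nonincreasing},\qquad\log\mathcal E(T)\ \text{is convex in }\log T.
\end{equation}

\subsection{An extremal inclusion}

We first show that the worst possible amplification is achieved, up to a constant, by an inclusion placed in a uniform field.

\begin{lemma}\label{l.block}
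There is $c_0(d,\Lambda)>0$ such that, for all small $\vt$, there is a continuous admissible field $b$, equal to $a_0$ in $B_{2\vt}$ and outside $B_{1/2}$, with $|\nabla X^b_{e_1}(0)|\geq2c_0\Gamma(\vt)$.
\end{lemma}

\begin{proof}
Constants depend only on $(d,\Lambda)$, and we write $\Gamma=\Gamma(\vt)$. For fixed $k\geq1$ and small $\vt$, we have $\Gamma(\vt/k)\leq k^{d/2}\Gamma$. We also have $\Gamma(k\vt)\leq C_k\Gamma$, by covering $B_{k\vt}$ with balls $B_{\vt/2}(y)$ such that $B_{1/2}(y)\subseteq B_1$. So $\Gamma(k\vt)$ and $\Gamma(\vt/k)$ are both comparable to $\Gamma$.

\step{1} We make the coefficients constant near the origin. Choose an admissible $a$ and an $a$-harmonic $v$ with $\av{\nabla v}{B_1}=1$ and $\av{\nabla v}{B_\vt}\geq\Gamma/2$. Replace $a$ by $a_0$ in $B_\vt$, and solve again with the same boundary values. By~\eqref{e.modify}, the new $v$ satisfies $\av{\nabla v}{B_1}\leq\Lambda$ and $\av{\nabla v}{B_\vt}\geq c\Gamma$. Hence also $\av{\nabla v}{B_{2\vt}}\leq C\Gamma$.

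By the higher integrability estimate of Meyers~\cite{Me}, at most half of $\int_{B_\vt}|\nabla v|^2$ comes from the shell $B_\vt\setminus B_{(1-c)\vt}$, if $c$ is small. So $|\nabla v(y)|\geq c\Gamma$ at some $y\in B_{(1-c)\vt}$. We map $B_{1/2}(y)$ onto $B_1$ and extend $a$ by $a_0$. This gives an admissible $a$, equal to $a_0$ in $B_{c\vt}$, and an $a$-harmonic $v$ in $B_1$ with
\[
\|\nabla v\|_{L^2(B_1)}\leq C,\qquad|\nabla v(0)|\geq c\Gamma.
\]

\step{2} The dipole field. Let $e:=\nabla v(0)/|\nabla v(0)|$, and define $g\in\dot H^1$ by
\begin{equation}\label{e.dipole}
\int\nabla\psi\cdot a\nabla g=\fint_{B_{c\vt}}e\cdot\nabla\psi\qquad\text{for all }\psi\in\dot H^1.
\end{equation}
The right side equals $e\cdot\nabla\psi(0)$ if $\psi$ is harmonic in $B_{c\vt}$. Test with the solution of $\nabla\cdot a\nabla\psi=\nabla\cdot f$, where $f\in L^2$ vanishes in $B_{1/4}$. By the definition of $\Gamma$ we get $|\int f\cdot\nabla g|\leq C\Gamma\|f\|_{L^2}$. Thus, for any admissible $a$,
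\begin{equation}\label{e.gupper}
\|\nabla g\|_{L^2(\R^d\setminus B_{1/4})}\leq C\Gamma.
\end{equation}
Next let $\chi$ be a cutoff function between $B_{1/2}$ and $B_1$, and let $\bar v,\bar g$ be the means of $v,g$ on the annulus $B_1\setminus B_{1/2}$. Test~\eqref{e.dipole} with $\chi(v-\bar v)$, and the equation of $v$ with $\chi(g-\bar g)$. By Poincar\'e's inequality,
\[
c\Gamma\leq|\nabla v(0)|=\int\nabla\chi\cdot a\big((v-\bar v)\nabla g-(g-\bar g)\nabla v\big)\leq C\|\nabla g\|_{L^2(B_1\setminus B_{1/2})}.
\]

Now replace $a$ by $a_0$ outside $B_{1/2}$, and redefine $g$ by~\eqref{e.dipole}. By~\eqref{e.modify}, we still have $\mathcal E(\frac12)\geq c\Gamma^2$. By~\eqref{e.gupper} and the Meyers estimate, $\mathcal E(\frac12+c)\geq\frac12\mathcal E(\frac12)$ for a small $c>0$. It follows from~\eqref{e.exterior} that, for every $T\geq1$,
\[
\int_{B_{2T}\setminus B_T}|\nabla g|^2\geq\tfrac12\mathcal E(T)\geq c(T)\Gamma^2.
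\]
Since $|\nabla g|\leq C\Gamma$ outside $B_1$, we conclude that
\begin{equation}\label{e.glower}
\int_{B_{2T}\setminus B_T}|\nabla g|\geq c(T)\Gamma.
\end{equation}

\step{3} Coupling to a uniform field. Let $X:=X^a_{e_1}$. Since $\|\nabla X-e_1\|_{L^2}\leq C$ and $X$ is harmonic outside $B_{1/2}$, we can fix $T(d,\Lambda)\geq1$ such that $|\nabla X-e_1|\leq\frac12$ outside $B_T$. Choose a measurable field $\mathsf m$ of reflection matrices on $B_{2T}\setminus B_T$ with $\nabla g\cdot\mathsf m\nabla X=|\nabla g||\nabla X|$, and extend it by zero.

For small $\tau>0$ the field $a':=a+\tau\mathsf m$ is admissible. The function $X':=X^{a'}_{e_1}$ satisfies $\|\nabla(X'-X)\|_{L^2}\leq C\tau$. Testing~\eqref{e.dipole} with $X'-X$, and using~\eqref{e.gupper} and~\eqref{e.glower}, we obtain
\[
|e\cdot(\nabla X'(0)-\nabla X(0))|=\tau\Big|\int\nabla g\cdot\mathsf m\nabla X'\Big|\geq\tau(c-C\tau)\Gamma.
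\]
Fix $\tau$ small. Then one of $|\nabla X(0)|$ and $|\nabla X'(0)|$ is at least $c\Gamma$. We take the corresponding field, shrink it by the factor $8T$, and replace $\vt$ by a constant multiple. We may then assume that it equals $a_0$ in $B_{3\vt}$ and outside $B_{1/4}$.

Finally, if $b,b'$ are admissible and equal $a_0$ in $B_\vt$ and outside $B_1$, then~\eqref{e.modify} gives
\begin{equation}\label{e.stable}
|\nabla X^{b'}_{e_1}(0)-\nabla X^b_{e_1}(0)|\leq C\vt^{-d/2}\|(b'-b)\nabla X^b_{e_1}\|_{L^2}.
\end{equation}
A sufficiently fine mollification therefore has the required properties.
\end{proof}

\subsection{A random medium with large gradients}

Let $\mathcal Z:=(8d)^{-1}\Z^d$. Let $\chi\geq0$ be a Lipschitz function supported in $B_{1/4}$ with $\sum_{z\in\mathcal Z}\chi(\cdot-z)=1$. Let $\mathcal S$ be a countable dense set of constant admissible matrices which contains $a_0$. Take independent, identically distributed $(A_z)_{z\in\mathcal Z}$ in $\mathcal S$ such that every value has positive probability and $\P[A_z\neq a_0]=\ep_0$. The constant $\ep_0(d,\Lambda)>0$ is chosen below. Set
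\[
a(x):=\sum_{z\in\mathcal Z}\chi(x-z)A_z,\qquad\mathsf w(x):=\sum_{z\in\mathcal Z}\chi(x-z)\mathbf 1_{\{A_z=a_0\}}.
\]
These fields are Lipschitz and satisfy (P).

By Proposition~\ref{p.AFK}, almost surely there is an $a$-harmonic function $U$ on $\R^d$, unique up to a constant, such that $U-x_1$ is sublinear. Since every value of $A_z$ has positive probability, almost surely this also holds for all configurations obtained by changing finitely many $A_z$. By uniqueness, such a change alters $U$ by an element of $\dot H^1$.

\begin{lemma}\label{l.moments}
If $\ep_0$ is small enough, then for every $\gamma'\in(0,\gamma)$ there is $c>0$ such that $\langle\mathsf w|\nabla U|^n\rangle\geq(c\,n^{\gamma'/d})^n$ for all large $n$.
\end{lemma}

\begin{proof}
Let $D:=\max\{3,2(\Lambda+1)/c_0\}$. Call a configuration \emph{prepared at radius $r$} if $A_z=a_0$ for $|z|<r+1$ and
\[
0<\av{\nabla U}{B_r}\leq D|\nabla U(0)|.
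\]

\step{1} Let $R\geq1$. Reset $A_z$ to $a_0$ for $|z|<R+1$, and call the resulting field and solution $a^0$ and $U^0$. We claim that, with probability at least $\frac12$, this configuration is prepared at radius $R$ and $|\nabla U^0(0)|\geq\frac12$.

The energy estimate for the corrector gives $\langle|\nabla U-e_1|^2\rangle\leq\langle|a-a_0|^2\rangle\leq C\ep_0$. Moreover $a-a^0$ is supported in $B_{R+2}$, and
\[
|(a-a^0)\nabla U|\leq C|\nabla U-e_1|+|a-a_0|+|a^0-a_0|.
\]
By~\eqref{e.modify}, $\E\av{\nabla U^0-e_1}{B_R}^2\leq C\ep_0$. For small $\ep_0$, we thus have $\av{\nabla U^0-e_1}{B_R}\leq\frac12$ with probability at least $\frac12$. The claim follows from the mean value property. Note that $U^0$ depends only on the $A_z$ with $|z|\geq R+1$.

\step{2} We show that there is $\lambda(d,\Lambda)\in(0,\frac12)$ with the following property. For every small $\vt$ there are a finite set $\mathcal S_\vt\subseteq\mathcal S$ containing $a_0$, and $r_0\geq1/\vt$, such that the following holds. If a configuration is prepared at radius $r\geq r_0/\lambda$, then we can change the $A_z$ with $|z|<\lambda r$ to values in $\mathcal S_\vt$ so that the new configuration is prepared at radius $\vt\lambda r$, and the new solution $U'$ satisfies
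\begin{equation}\label{e.gain}
|\nabla U'(0)|\geq\tfrac12c_0\Gamma(\vt)|\nabla U(0)|.
\end{equation}

Let $\xi:=\nabla U(0)$. Take the field of Lemma~\ref{l.block}, rotate it so that $e_1$ goes to $\xi/|\xi|$, and dilate it by $\lambda r$. Let the new $A_z$ be an element of $\mathcal S_\vt$ nearest to its value at $z$. Now rescale space so that $\lambda r$ becomes $1$. The new coefficient field $a'$ agrees in $B_{1/\lambda}$ with a field $b$ which equals $a_0$ in $B_\vt$ and outside $B_1$. If $\mathcal S_\vt$ is a fine enough net and $r_0$ is large enough, then $b$ is uniformly close to the rotated field. So by~\eqref{e.stable},
\[
|\nabla X^b_\xi(0)|\geq c_0\Gamma(\vt)|\xi|.
\]
Put $w:=U'-U$ and $w_0:=X^b_\xi-\xi\cdot x$. These belong to $\dot H^1$, and
\[
-\nabla\cdot a'\nabla(w-w_0)=\nabla\cdot\big((b-a_0)(\nabla U-\xi)+(a'-b)\nabla w_0\big).
\]
Since $U$ is harmonic in $B_{1/\lambda}$, we have $|\nabla U-\xi|\leq C\lambda D|\xi|$ in $B_1$. The field $a'-b$ vanishes in $B_{1/\lambda}$, and $\|\nabla w_0\|_{L^2(\R^d\setminus B_{1/\lambda})}\leq C\lambda^{1/2}|\xi|$ by~\eqref{e.exterior}. Hence, for a small $\lambda$ which does not depend on $\vt$,
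\[
\av{\nabla(U'-X^b_\xi)}{B_1}\leq C(\lambda D+\lambda^{1/2})|\xi|\leq\min\{1,c_0/2\}|\xi|.
\]
The function $U'-X^b_\xi$ is $b$-harmonic in $B_1$ and harmonic in $B_\vt$. So its gradient at the origin is at most $\frac12c_0\Gamma(\vt)|\xi|$, which proves~\eqref{e.gain}. Also $\av{\nabla X_\xi^b}{B_1}\leq\Lambda|\xi|$ by~\eqref{e.modify}, and therefore
\[
\av{\nabla U'}{B_\vt}\leq(\Lambda+1)\Gamma(\vt)|\xi|\leq D|\nabla U'(0)|.
\]
Thus the new configuration is prepared at the required radius.

\step{3} By~\eqref{e.gamma}, we may fix $\vt$ with $\frac12c_0\Gamma(\vt)\geq(\vt\lambda)^{-\gamma'}$. Starting from the event in Step 1, with $R$ large, apply Step 2 until the radius falls below $r_0/\lambda$. The final radius is at least $\vt r_0\geq1$. We obtain values in $\mathcal S_\vt$ for the $A_z$ with $|z|<R+1$, depending on the remaining variables, for which
\[
a=a_0\ \text{ and }\ \mathsf w=1\ \text{ in }B_1,\qquad|\nabla U(0)|\geq cR^{\gamma'}.
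\]
Any prescribed choice of these values has probability at least $\exp(-CR^d)$. By independence and Fubini's theorem, the displayed event has probability at least $\frac12\exp(-CR^d)$. On it $U$ is harmonic in $B_1$, so Jensen's inequality and stationarity give
\[
\langle\mathsf w|\nabla U|^n\rangle\geq c\exp(-CR^d)(cR^{\gamma'})^n.
\]
We conclude by taking $R=n^{1/d}$.
\end{proof}

\subsection{The nonlinear perturbation}

\begin{proof}[Proof of Theorem~\ref{t.lower}]
For a small $\ep_1>0$ and signs $\varsigma_n\in\{-1,1\}$ to be chosen, define
\[
L(p,x):=\tfrac12p\cdot a(x)p+\mathsf w(x)V(p),\qquad
V(p):=e^{-|p|^2}\sum_{n\geq4\text{ even}}\varsigma_n\ep_1^n\sum_{j=1}^d\sin^n(n^{s-1}p_j).
\]
Let $L_n$ be defined in the same way, keeping only the terms of index less than $n$.

\step{1} The hypotheses. The $k$th derivative of $\sin^n(n^{s-1}t)$ is at most $n^{sk}\leq C^kk!^se^{n/2}$ in absolute value. Hence $|D^kV|\leq\ep_1C^{k+1}k!^s$, and $D^2V\to0$ at infinity, uniformly in the signs. Choose $\ep_1$ so that $|D^2V|\leq(\Lambda-1)/2$. Then
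\[
D_p^2L(p,x)=\sum_z\chi(x-z)\big(A_z+\mathbf 1_{\{A_z=a_0\}}D^2V(p)\big)
\]
is admissible. Thus $L$ and all the $L_n$ satisfy (L), (P), (G$_s$) and (Q). In particular their effective Lagrangians are smooth.

\step{2} We show that, with $\beta_n:=\ep_1^nn^{(s-1)n}$ and $M_n:=\langle\mathsf w\sum_j(\partial_jU)^n\rangle$,
\begin{equation}\label{e.taylor}
\partial_1^n\Lb(0)=\partial_1^n\Lb_n(0)+\varsigma_n\,n!\,\beta_nM_n\qquad\text{for even }n\geq4.
\end{equation}
Let $Y_t$ and $Y_t^n$ be the fields $\nabla U_{te_1}$ for $L$ and $L_n$. Both vanish at $t=0$, because $D_pL(0,\cdot)=D_pL_n(0,\cdot)=0$. By~\eqref{e.all2} and the tail bound on $\X$, the fields $Y_t/t$ and $Y_t^n/t$ are bounded in $L^q(\P\otimes dx|_\square)$ for $0<|t|\leq1$ and every $q<\infty$. We have $\nabla\cdot(aY_t+\mathsf w\,DV(Y_t))=0$ and $|DV(p)|\leq C|p|^2$. The energy estimate gives
\[
\langle|Y_t-t\nabla U|^2\rangle\leq C\langle|Y_t|^4\rangle\leq Ct^4.
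\]
So $Y_t/t\to\nabla U$ in every $L^q$, and the same is true of $Y_t^n/t$. By the minimization formula in~\eqref{e.cell},
\[
\langle(L-L_n)(Y_t,\cdot)\rangle\leq\Lb(te_1)-\Lb_n(te_1)\leq\langle(L-L_n)(Y_t^n,\cdot)\rangle.
\]
Moreover $|(L-L_n)(p,x)-\varsigma_n\beta_n\mathsf w(x)\sum_jp_j^n|\leq C_n|p|^{n+1}$ for all $p$. Both outer terms are therefore $\varsigma_n\beta_nM_nt^n+o(t^n)$, which proves~\eqref{e.taylor}.

\step{3} The number $\partial_1^n\Lb_n(0)$ depends only on the signs of index less than $n$. We choose $\varsigma_n$ inductively so that the two terms on the right of~\eqref{e.taylor} do not have opposite signs. Since $\sum_jp_j^n\geq d^{-n/2}|p|^n$, Lemma~\ref{l.moments} gives, for every $\gamma'\in(0,\gamma)$ and all large even $n$,
\[
|\partial_1^n\Lb(0)|\geq n!\,\beta_nM_n\geq c^n\,n^{(s+\gamma'/d)n}.
\]
The matching upper bound is Theorem~\ref{t.upper}.
\end{proof}

\section{Non-analytic minimizers and the Lipschitz endpoint}\label{s.rest}

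\begin{proof}[Proof of Corollary~\ref{c.hilbert}]
The symmetric matrices orthogonal to $D^2\Lb(0)$ form a hyperplane in which the invertible matrices are dense. Choose a basis $H_1,\ldots,H_k$ of it consisting of invertible matrices. Let $u_l$ solve~\eqref{e.hom} in $B_1$ with boundary values $\frac\tau2x\cdot H_lx$. By the De Giorgi--Nash and Schauder estimates, $u_l$ is smooth, and $u_l/\tau\to\frac12x\cdot H_lx$ in $C^2_{\mathrm{loc}}$ as $\tau\to0$. So for small $\tau$, each $\nabla u_l$ vanishes at a point $x_l$ near $0$, and the matrices $\nabla^2u_l(x_l)$ are invertible and linearly independent.

Suppose that all the $u_l$ are of Gevrey class $s'$, with $1\leq s'<s+\gamma/d$. This class is stable under differentiation, composition and inversion of diffeomorphisms~\cite{Ko}. Hence $H_l(p):=\nabla^2u_l((\nabla u_l)^{-1}(p))$ is of class $s'$ near $p=0$. By~\eqref{e.hom}, $D^2\Lb(p)$ is orthogonal to all the $H_l(p)$. Thus $D^2\Lb=e^hB$ near $0$, where $h$ is smooth and $B$, a unit normal to their span, is of class $s'$. Contracting the identity $\partial_m(e^hB_{ij})=\partial_j(e^hB_{im})$ with $B^{-1}$ gives
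\[
(d-1)\,\partial_mh=\sum_{i,j}(B^{-1})_{ij}(\partial_jB_{im}-\partial_mB_{ij}).
\]
So $h$, and with it $\Lb$, is of class $s'$ near $0$. This contradicts Theorem~\ref{t.lower}. Since the classes are nested and there are finitely many $u_l$, one of these solutions has the stated property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.endpoint}]
Fix $|p|\leq\M+1$ and a unit vector $e$. By~\cite[Theorem 2.2]{AFK2}, the linearized correctors $\psi^{(k)}=\psi^{(k)}_{p,e}$, for $1\leq k\leq\NN$, have stationary gradients of mean zero with $\langle|\nabla\psi^{(k)}|^q\rangle\leq C_q$ for every $q<\infty$. Their defining equations say that, if
\[
Y_t:=\nabla U_p+te+\sum_{k=1}^{\NN}\frac{t^k}{k!}\nabla\psi^{(k)},
\]
then the Taylor coefficients of $t\mapsto D_pL(Y_t,\cdot)$ at $0$, up to order $\NN$, are divergence-free. By Taylor's formula and the moment bounds, for $|t|\leq1$, the field $D_pL(Y_t,\cdot)$ is the sum of a stationary divergence-free field and a remainder $\mathcal R_t$ with $\langle|\mathcal R_t|^2\rangle\leq C|t|^{2\NN+2}$.

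The field $Z:=\nabla U_{p+te}-Y_t$ is a stationary gradient of mean zero. By~\eqref{e.cell} and uniform convexity,
\[
0\geq\Lb(p+te)-\langle L(Y_t,\cdot)\rangle\geq\langle\mathcal R_t\cdot Z\rangle+\tfrac12\langle|Z|^2\rangle\geq-C|t|^{2\NN+2}.
\]
Now expand $L$ to order $\NN+2$ around $\nabla U_p$. By (C$_\NN$) and the moment bounds, $\langle L(Y_t,\cdot)\rangle$ is within $C|t|^{\NN+3}$ of a polynomial in $t$ of degree at most $\NN+2$. Since $2\NN+2\geq\NN+3$, the same holds for $\Lb(p+te)$.

The finite differences of $\Lb$ of order $\NN+3$ with step $te$ are therefore $O(|t|^{\NN+3})$, uniformly in $p$ and $e$. Hence the distributional derivatives $\partial_e^{\NN+3}\Lb$ are uniformly bounded in $B_\M$. Polarization and the bound $|D^2\Lb|\leq\Lambda$ complete the proof.
\end{proof}

\appendix
\section{Deterministic regularity estimates}\label{a.det}

Here $L$ satisfies (L) and (G$_s$). Fix $\gamma_1\in(\gamma,1)$ and put $\alpha_1:=1-\gamma_1$.

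\begin{lemma}
If $b$ is admissible and $-\nabla\cdot b\nabla v=\nabla\cdot f$ in $B_R$, then, for $\rho\leq R$,
\begin{equation}\label{e.morrey}
\av{\nabla v}{B_\rho}\leq C(R/\rho)^{\gamma_1}\big(\av{\nabla v}{B_R}+\|f\|_{L^\infty(B_R)}\big).
\end{equation}
If $u$ solves~\eqref{e.pde} in a ball $B_r$ with $r\leq4$, then
\begin{equation}\label{e.C1a}
\|\nabla u\|_{L^\infty(B_{r/2})}+r^{\alpha_1}[\nabla u]_{C^{0,\alpha_1}(B_{r/2})}\leq C\big(1+\av{\nabla u}{B_r}\big).
\end{equation}
\end{lemma}

\begin{proof}
Choose $\vt$ with $\Gamma(\vt)\leq\vt^{-\gamma_1}$. Comparing $v$ with its $b$-harmonic replacement in $B_\rho$ gives $\av{\nabla v}{B_{\vt\rho}}\leq\vt^{-\gamma_1}\av{\nabla v}{B_\rho}+C\|f\|_{L^\infty}$. Iteration yields~\eqref{e.morrey}.

The $L^\infty$ bound in~\eqref{e.C1a} is classical; see for instance~\cite[Proposition A.3]{AFK1}. By (L), the difference quotients of $u$ solve equations $-\nabla\cdot b\nabla v=\nabla\cdot f$ with $b$ admissible and $|f|\leq\K(1+\|\nabla u\|_{L^\infty})$. The H\"older bound then follows from Caccioppoli's inequality, \eqref{e.morrey} and Morrey's lemma.
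\end{proof}

The next lemma is the only place where (Q) is used.

\begin{lemma}\label{l.small}
Let $u_1,u_2$ solve~\eqref{e.pde} in $B_2$, with $1+\|\nabla u_i\|_{L^\infty(B_2)}\leq H$. Let
\begin{equation}\label{e.bdef}
b(x):=\int_0^1D^2_pL\big((1-t)\nabla u_1(x)+t\nabla u_2(x),x\big)\,dt,
\end{equation}
and let $v$ be $b$-harmonic in $B_{\rho'}$, where $0<\rho\leq\rho'\leq1$.
\begin{enumerate}
\item[(i)] If $\rho'\leq H^{-1/\alpha_1}$, then $\av{\nabla v}{B_\rho}\leq C\av{\nabla v}{B_{\rho'}}$.
\item[(ii)] If \textup{(Q)} holds, then $\av{\nabla v}{B_\rho}\leq C_\ep H^\ep\av{\nabla v}{B_{\rho'}}$ for every $\ep>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{e.C1a} we have $[b]_{C^{0,\alpha_1}(B_1)}\leq CH$, so (i) is the Schauder estimate. For (ii), write
\[
D(r):=\av{\nabla v}{B_r},\qquad h(r):=1+\max_i\|\nabla u_i\|_{L^\infty(B_r)},
\]
and fix $\vt,\delta\in(0,\frac14)$.

\step{1} We claim that there are $C_*(d,\Lambda)<\infty$, and $r_0>0$ and $H_0<\infty$ depending also on $\vt$, $\delta$ and the constants in the hypotheses, such that
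\begin{equation}\label{e.doubling}
r\leq\min\{r_0,\rho'\}\ \text{ and }\ h(r/2)\geq\max\{H_0,\delta h(r)\}\quad\Longrightarrow\quad D(\vt r)\leq C_*D(r).
\end{equation}
Otherwise there is a sequence of counterexamples, with varying Lagrangians, along which $r\to0$ and $h(r)\to\infty$. The fields $a_\infty$ are admissible and uniformly Lipschitz, so along a subsequence $a_\infty(r\,\cdot)$ converges uniformly on $B_1$ to a constant matrix $a_*$. By (Q),
\[
\sup_{|p|\leq h(r)}|D_pL(p,x)-a_\infty(x)p|=o(h(r)).
\]
By~\eqref{e.C1a}, along a further subsequence, the functions $(u_i(r\,\cdot)-u_i(0))/(rh(r))$ converge in $C^1_{\mathrm{loc}}(B_1)$ to $a_*$-harmonic functions. Since $h(r/2)\geq\delta h(r)$, one of the two limits is not constant, and so its gradient is nonzero almost everywhere. At such points, the first argument of $D^2_pL$ in~\eqref{e.bdef} tends to infinity for all but at most one value of $t$. Hence $b(r\,\cdot)\to a_*$ almost everywhere in $B_1$.

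Rescale $v$ to $B_1$ and normalize it so that $D(r)=1$. Since the coefficients converge almost everywhere, a subsequence of these functions converges in $H^1_{\mathrm{loc}}(B_1)$, modulo constants, to an $a_*$-harmonic function. Its gradient is bounded on $B_{1/2}$ by a constant depending only on $(d,\Lambda)$. This is a contradiction if $C_*$ exceeds that constant.

\step{2} We descend from $r=\min\{\rho',r_0\}$, which costs a constant. We stop when $\vt r<\rho$ or $r\leq H^{-1/\alpha_1}$, since then $D(\rho)\leq CD(r)$, trivially or by (i). At any other radius, one of three cases occurs.
\begin{itemize}
\item If $h(r/2)<H_0$, then~\eqref{e.C1a} and the Schauder estimate give $D(\rho)\leq C(H_0)D(r)$, and we stop.
\item If $h(r/2)<\delta h(r)$, we replace $r$ by $r/2$, at the cost of a factor $2^{d/2}$. Since $1\leq h\leq H$, this happens at most $\log H/\log(1/\delta)$ times.
\item Otherwise~\eqref{e.doubling} applies, and we replace $r$ by $\vt r$, at the cost of a factor $C_*$. This happens at most $1+\log H/(\alpha_1\log(1/\vt))$ times.
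\end{itemize}
If $\vt$ and $\delta$ are small enough, the product of these factors is at most $C_\ep H^\ep$.
\end{proof}

\end{document}
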